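\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,algorithm,algorithmic,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\olp}{\mathsf{OLP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\muh}{\widehat{\mu}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Quantum Structure Learning from Sparse Linear Prediction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

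\begin{abstract}
The interaction graph of a classical spin system on $n$ sites can be learned at any constant temperature from $O(\log n)$ samples in polynomial time. For quantum Gibbs states, the efficient algorithms known to us need either the list of interactions or a high temperature. We remove both requirements by reducing the problem, one qubit at a time, to a black box for linear prediction under $\ell_1$ constraints. For any $k$-local Hamiltonian of bounded degree and any constant temperature, the resulting algorithm finds the interactions and estimates them to any fixed accuracy from $O(\log n)$ copies of the Gibbs state. It uses non-adaptive single-qubit measurements and $\widetilde O(n^{3k+1})$ classical time, so the temperature affects only the constants. If only the total interaction strength at each qubit is bounded, the same algorithm estimates all $k$-body coefficients. A variant that runs on a quantum computer has cost polynomial in both $n$ and the inverse accuracy.
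\end{abstract}

\section{Introduction}

A quantum system in thermal equilibrium is described by the Gibbs state of its Hamiltonian. In Hamiltonian learning we receive copies of this state and must infer the Hamiltonian. In \emph{parameter learning} we are told which terms may be present. In \emph{structure learning} we know only that each term involves at most $k$ of the $n$ qubits, and we must discover which qubits interact.

For classical systems, structure learning is well understood. At any constant temperature, a logarithmic number of samples and polynomial time suffice \cite{bresler,vuffray,km}. For quantum systems, parameter learning has been solved efficiently, first at high temperature \cite{hkt} and then at every constant temperature \cite{blmt,narayanan,can}. These algorithms are given a list of terms whose interaction graph has bounded degree. The list of all $k$-body terms does not have this property. Whether the structure itself can be learned efficiently is a recurring question in this literature (see \cite{hkt,blmt2,can}), and to our knowledge it has been answered only at high temperature \cite{ltw}.

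Our approach parallels the reduction of Bresler, Park and Persu \cite{bpp} from sparse PCA to sparse linear regression. They predict each coordinate from all the others using a black box, of which they require only a prediction guarantee. They then read off the hidden structure from a statistic $Q$ that compares the performance of two predictors. This plan does not apply literally to a quantum state. A qubit has no conditional distribution given the other qubits, and non-commuting terms spread its dependence beyond its neighbors. Nevertheless, we find a score that is \emph{linear} in the candidate Hamiltonian and for which a similar plan works.

\subsection{Our contributions}

We turn any online linear predictor with small regret into a structure learning algorithm for quantum Gibbs states. In particular:

\begin{itemize}
\item For support recovery: at every constant temperature, we recover the terms of a bounded-degree $k$-local Hamiltonian from $O(\log n)$ copies in time $\widetilde O(n^{3k+1})$, provided that the nonzero coefficients are bounded away from zero. The number of copies is optimal in $n$.

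\item For dense interactions: if only the total strength at each qubit is bounded, we estimate every $k$-body coefficient with the same resources. For $k=2$ this gives all pairwise couplings. No geometry, degree bound or decay of correlations is assumed.

\item For high accuracy: on a quantum computer, error $\eps$ costs $n^{O(k)}\eps^{-O(k^2\lambda^2)}$ copies and gates. Here $\lambda$ is the interaction strength per qubit in units of the temperature.

\item The first two results need only estimates of low-weight Pauli expectations to constant accuracy. They therefore tolerate a small constant fraction of corrupted measurements.
\end{itemize}

\section{Preliminaries}

\subsection{Problem formulation}

A \emph{Pauli string} $P$ is a tensor product of $n$ matrices from $\{I,X,Y,Z\}$. Its support is the set of qubits on which it is not $I$, and its weight $|P|$ is the size of its support. Let $\cP$ be the set of strings of weight between $1$ and $k$, and let $M=|\cP|\le(4n)^k$. We identify a Hamiltonian $G=\sum_{P\in\cP}G_PP$ with its real coefficient vector. We write $\|\cdot\|$ for the operator norm, $|\cdot|_1$ for the $\ell_1$ norm of the Pauli coefficients, and $\ad_G(Y)=[G,Y]$.

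We absorb the inverse temperature into the unknown Hamiltonian $H$. The learner receives copies of
\[
\rho=e^{-H}/\tr e^{-H}.
\]
We always assume the following, for a known $\lambda\ge1$.
\begin{enumerate}[label=(C\arabic*)]
\item\label{c1} $H$ lies in $\cK=\big\{G:\ \sum_{P:\,j\in\supp P}|G_P|\le\lambda\text{ for every qubit }j\big\}$.
\end{enumerate}
Low temperature corresponds to large $\lambda$, and $\lambda$ may be any constant.

\paragraph{Estimation}
Write $W\succeq P$ if $W$ agrees with $P$ on $\supp P$, and $W\succ P$ if in addition $W\ne P$. In this case $WP$ is the string $W$ with the factors of $P$ removed. The \emph{effective coefficient} of $P$ in $G$ is
\[
m_P(G)=\sum_{W\in\cP:\,W\succeq P}G_W\tr(\rho\,WP).
\]
Our first goal is to estimate every $m_P(H)$. Note that $m_P(H)=H_P$ whenever no term of $H$ strictly extends $P$, and in particular whenever $|P|=k$. For smaller $P$ the correction is natural, since many weak couplings can imitate a field.

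\paragraph{Support recovery}
Our second goal is to estimate every $H_P$ and to find $\supp H=\{P:H_P\neq0\}$. For this we make the usual sparsity assumption.
\begin{enumerate}[label=(C\arabic*),start=2]
\item\label{c2} Each qubit lies in the support of at most $d$ nonzero terms of $H$.
\end{enumerate}

\subsection{Background on linear prediction}

Online linear prediction proceeds in rounds $\ell=1,\dots,L$. The predictor announces $K_\ell\in\cK$, then sees a vector $g_\ell\in\mathbb R^{\cP}$ and earns $\ip{g_\ell}{K_\ell}$. It aims to earn nearly as much as the best fixed element of $\cK$. We call the predictor $\olp$ and use only the following property.

\begin{condition}[Black-box condition]\label{cond}
Suppose that each $g_\ell$ has at most one nonzero entry, of magnitude at most $B$. Then
\[
\sum_{\ell=1}^L\ip{g_\ell}{G-K_\ell}\le\lambda B\sqrt{nL}\qquad\text{for all }G\in\cK .
\]
\end{condition}

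Online gradient ascent \cite{zinkevich} satisfies this with $O(n^{k-1}\log n)$ operations per round (Appendix~\ref{app:olp}). Our running times refer to that implementation and count arithmetic operations.

\section{Algorithms and main results}

We first identify the quantity to be predicted at each qubit. We then construct the statistic, and finally state the algorithms and their guarantees.

\subsection{The linear model}

Fix a qubit $i$ and a Pauli matrix $A$ on it. The \emph{response} of $A$ to the rest of the system is
\[
[H,A]=2\sum_{P\in\cP:\ PA=-AP}H_P\,PA .
\]
This is a linear combination of known features whose coefficients have $\ell_1$ norm at most $2\lambda$. Every term acting on qubit $i$ appears in the response of $X_i$ or of $Z_i$. So we have a sparse linear model at each qubit, and a candidate $K\in\cK$ predicts its response to be $[K,A]$.

The response cannot be measured without knowing $H$, so there are no labels to regress on. We instead test predictions against a consequence of equilibrium. A transition that raises the energy by $u$ is $e^{-u}$ times as likely as its reverse.

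\subsection{Designing the statistic}\label{sec:stat}

Fix a resolution $\sigma\in(0,1/2]$. Given $K\in\cK$, let $A(t)=e^{iKt}Ae^{-iKt}$ and define
\begin{equation}\label{eq:F}
F_u=\frac1{\sqrt{2\pi}}\int f(t)\,e^{-iut}A(t)\,dt,\qquad f(t)=(\sigma^2/\pi)^{1/4}e^{-\sigma^2t^2/2}.
\end{equation}
Integrals are over $\mathbb R$ unless indicated otherwise. This is the operator Fourier transform of \cite{ckbg}. It extracts the part of $A$ that, according to $K$, changes the energy by about $u$. We weight these parts by
\[
w(u)=\frac1{(1+u^2)(1+e^u)},\qquad\text{so that}\qquad w(-u)=e^uw(u),\quad |w'|\le1,\quad\int w=\frac\pi2 .
\]
The \emph{score} of a Hamiltonian $G$ is the weighted change in $G$ caused by these transitions:
\[
\Gamma_K(G)=\int w(u)\re\tr\big(\rho\,F_u^\dagger\,[G,F_u]\big)\,du .
\]
It is linear in $G$, and it can be estimated from copies of $\rho$.

The score $\Gamma_K(H)$ alone says little about the quality of $K$. As in \cite{bpp}, the remedy is to subtract a baseline. Our statistic is the advantage of the true Hamiltonian over the candidate:
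\[
Q_A(K)=\Gamma_K(H)-\Gamma_K(K).
\]
Up to an additive $\sigma^2/2$, this is a nonnegative quadratic form, and it controls the prediction error $[H-K,A]$ (Lemma~\ref{lem:Q}). We cannot evaluate $Q_A$, and we do not claim that it is convex. Neither is needed. If we give the black box the linear payoff $\Gamma_{K_\ell}$ in round $\ell$, then $\sum_\ell Q_A(K_\ell)$ is exactly its regret against $H$.

It is enough to supply the payoff approximately.

\begin{definition}\label{def:oracle}
A \emph{score oracle with range $B$} takes $A$ and $K\in\cK$ and returns a random $g\in\mathbb R^\cP$. The vector $g$ has at most one nonzero entry, of magnitude at most $B$, and
\[
|\ip{\E g}{G}-\Gamma_K(G)|\le\sigma^2/8\qquad\text{for all }G\in\cK .
\]
\end{definition}

Appendix~\ref{app:calc} constructs two such oracles. The first is classical. It needs only estimates $\muh(W)$ of $\tr(\rho W)$ for strings $W$ of constant weight. The second runs a quantum circuit on fresh copies of $\rho$.

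\subsection{Algorithms}

The parameters $\sigma$ and $L$ are fixed in Appendix~\ref{app:main}.

\begin{algorithm}[H]
\caption{$Q$-estimation}\label{alg:est}
\begin{algorithmic}
\STATE Input: a score oracle and estimates $\muh$
\FOR{$A\in\{X_1,Z_1,\dots,X_n,Z_n\}$}
\STATE Start a new instance of $\olp$
\FOR{$\ell=1,\dots,L$}
\STATE Get $K_\ell$ from $\olp$, call the oracle on $(A,K_\ell)$, and pass its answer $g_\ell$ to $\olp$
\ENDFOR
\STATE $\overline K^A=\frac1L\sum_\ell K_\ell$
\ENDFOR
\FOR{$P\in\cP$}
\STATE Choose an $A$ above that anticommutes with $P$, and set $\widehat m_P=\sum_{W\succeq P}\overline K^A_W\,\muh(WP)$
\ENDFOR
\STATE Return $(\widehat m_P)_{P\in\cP}$
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[H]
\caption{$Q$-support recovery}\label{alg:supp}
\begin{algorithmic}
\STATE Input: as above, together with $d$ and $\eps$
\STATE Run Algorithm~\ref{alg:est} with accuracy $\eps_0=\eps/(4(2d+1)^k)$
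\FOR{$j=k,k-1,\dots,1$ and each $P$ of weight $j$}
\STATE $\widetilde H_P=\widehat m_P-\sum_{W\succ P}\widehat H_W\,\muh(WP)$
\STATE Set $\widehat H_P=\widetilde H_P$ if $|\widetilde H_P|>e_j:=2\eps_0(2d+1)^{k-j}$, and $\widehat H_P=0$ otherwise
\ENDFOR
\STATE Return $\widehat H$
\end{algorithmic}
\end{algorithm}

The guarantees follow, with proofs in Appendix~\ref{app:proofs}. Throughout, $\eps,\delta\in(0,1/2)$. A \emph{random Pauli measurement} measures each qubit in a basis chosen independently and uniformly from $\{X,Y,Z\}$.

\begin{theorem}[Estimation]\label{thm:est}
For all $k,\lambda,\eps$ there is a constant $C$ such that the following holds under \ref{c1}. Given random Pauli measurements of $C\log(n/\delta)$ copies of $\rho$, Algorithm~\ref{alg:est} runs in classical time $O_{k,\lambda,\eps}(n^{3k+1}\log^2(n/\delta))$. With probability at least $1-\delta$,
\[
|\widehat m_P-m_P(H)|\le\eps\qquad\text{for all }P\in\cP .
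\]
\end{theorem}

\begin{theorem}[Support recovery]\label{thm:supp}
Assume \ref{c1} and \ref{c2}. With the same resources, where the constants now also depend on $d$, Algorithm~\ref{alg:supp} returns $\widehat H$ such that, with probability at least $1-\delta$,
\[
\supp\widehat H\subseteq\supp H\qquad\text{and}\qquad\max_P|\widehat H_P-H_P|\le\eps .
\]
In particular, $\supp\widehat H=\supp H$ if every nonzero coefficient exceeds $\eps$ in magnitude.
\end{theorem}

\begin{theorem}[High accuracy]\label{thm:acc}
On a quantum computer, the error guarantees of Theorems~\ref{thm:est} and~\ref{thm:supp} can be achieved using at most
\[
C\,n^{O(k)}\,\eps^{-O(k^2\lambda^2)}\log(1/\delta)
\]
copies, gates and classical operations. The constants in the exponents are absolute. The factor $C$ depends only on $k$ and $\lambda$, and on $d$ for support recovery.
\end{theorem}

\subsection{Comments}

\paragraph{Number of copies}
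Hamiltonians built from $I$ and $Z$ include the Ising models, for which structure learning needs $\Omega(\log n)$ samples \cite{sw}. The number of copies in Theorem~\ref{thm:supp} is therefore optimal in $n$.

\paragraph{Size of the constants}
The constant in Theorem~\ref{thm:est} is very large. Our proof makes it doubly exponential in a power of $1/\eps$, and that power grows with $k\lambda$. Theorem~\ref{thm:acc} avoids this but uses polynomially many copies. We do not obtain both advantages at once. When the nonzero coefficients are bounded below by a constant, one can first find the support with Theorem~\ref{thm:supp} and then refine the coefficients with any parameter learning algorithm.

\subsection*{Robustness to corrupted measurements}

Theorems~\ref{thm:est} and~\ref{thm:supp} use one fact about the data: that $|\muh(W)-\tr(\rho W)|\le\eta$ for all $|W|\le r$, where $r$ and $\eta$ do not depend on $n$. Each $\muh(W)$ is a clipped average of numbers bounded by $3^r$, and we take enough copies to make its sampling error at most $\eta/2$. Both theorems therefore remain true if an adversary rewrites a fraction $\eta/(4\cdot3^r)$ of the measurement records.

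\section{Previous work}

We discuss algorithms with provable guarantees and the sources of the ideas we use. The comparison is with the work known to us, and very recent preprints may be missing.

\paragraph{Parameter learning}
Anshu, Arunachalam, Kuwahara and Soleimanifar \cite{aaks} showed that polynomially many copies suffice on lattices at any constant temperature. Haah, Kothari and Tang \cite{hkt} gave an efficient algorithm with optimal sample complexity at high temperature. Bakshi, Liu, Moitra and Tang \cite{blmt} obtained polynomial time at every constant temperature, and Narayanan \cite{narayanan} reduced the exponent of $1/\eps$ to a quadratic in the inverse temperature. Theorem~\ref{thm:acc} has an exponent of this form without knowledge of the terms. Chen, Anshu and Nguyen \cite{can} gave local algorithms that use logarithmically many copies. Their dependence on $\eps$ is much better than that of Theorem~\ref{thm:supp}. Their work is the closest to ours, since they also combine the operator Fourier transform with the equilibrium condition to control $[H-K,A]$. They search over candidates in a known neighborhood. Our linear score replaces that search.

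\paragraph{Structure learning}
The structure of a Hamiltonian can be learned from its real-time evolution \cite{blmt2}, which is a different form of access. Lewis, Tang and Wright \cite{ltw} treat Gibbs states at high temperature. We allow every constant temperature.

\paragraph{Regression based approaches}
Predicting each variable from the others is a standard method for graphical models \cite{mb}. We take the black-box formulation from \cite{bpp}, whose comparison statistic resembles ours. Klivans and Meka \cite{km} learn classical Markov random fields through an online learner whose regret against the true parameter bounds its prediction error. Our use of regret follows theirs, and Theorem~\ref{thm:est} is a quantum counterpart of their result for models of bounded width.

\paragraph{Energy and entropy}
The positivity behind Lemma~\ref{lem:Q} is a form of energy--entropy balance \cite{as}. It is closely related to the positivity of entropy production \cite{spohn}, whose link with approximate detailed balance is studied in \cite{bcv}. Artymowicz, Fawzi, Fawzi and Scalet \cite{affs} use the linearity of energy--entropy inequalities in the Hamiltonian to obtain semidefinite programs that certify parameter estimates. We prove a quantitative converse for an explicit family of test operators. The principle that a local operator cannot be negligible in a Gibbs state, which we need in Lemma~\ref{lem:coef}, appears in \cite{aaks,blmt,can}.

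\section{Conclusion}

We reduced structure learning for quantum Gibbs states to online linear prediction. This gives a polynomial-time algorithm that uses logarithmically many copies at every constant temperature.

Two quantitative questions remain. One is whether $\mathrm{poly}(1/\eps)\log n$ copies suffice under \ref{c1} alone. A filter that satisfies detailed balance exactly might help, since the narrow filter is the main source of our large constants. The other is whether the running time can be reduced to the classical $\widetilde O(n^k)$.

\appendix
\section*{Appendix}

Appendix~\ref{app:bg} implements the black box and proves standard commutator bounds. Appendix~\ref{app:calc} studies the operators $F_u$ and constructs the two oracles. Appendix~\ref{app:proofs} analyzes $Q$ and proves the theorems. Throughout,
\[
\tau=1/(4k\lambda),
\]
and $C_0$ denotes a constant that depends only on $k$ and $\lambda$ and may change from line to line.

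\section{Additional background}\label{app:bg}

\subsection{An implementation of the black box}\label{app:olp}

Start from $K_1=0$ and let $\alpha=\lambda\sqrt n/(B\sqrt L)$. The step $K_\ell+\alpha g_\ell$ changes one coordinate, so it can violate at most $k$ of the constraints defining $\cK$. Obtain $K_{\ell+1}$ by projecting onto each of these in turn. Each projection is a soft-thresholding of $O(n^{k-1})$ coordinates and is computed by sorting. It increases no magnitude, so $K_{\ell+1}\in\cK$. It also does not increase the Euclidean distance to any $G\in\cK$. Hence
\[
\|K_{\ell+1}-G\|_2^2\le\|K_\ell-G\|_2^2-2\alpha\ip{g_\ell}{G-K_\ell}+\alpha^2B^2 .
\]
Summing over $\ell$ and using $\|G\|_2^2\le n\lambda^2$ gives Condition~\ref{cond}.

\subsection{Commutator bounds}

The following estimates are standard; see \cite{adh} for the first two. The third is a Lieb--Robinson bound.

\begin{lemma}\label{lem:comm}
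Let $U$ be a Pauli string of weight at most $k$, and let $K,G,G_1,G_2,\ldots\in\cK$.
\begin{enumerate}[label=(\alph*)]
\item $\ad_{G_m}\cdots\ad_{G_1}(U)$ is a combination of strings of weight at most $k(m+1)$, and its $|\cdot|_1$ norm is at most $m!\,(2k\lambda)^m$.
\item $\|e^{zK}Ue^{-zK}\|\le2$ whenever $|\re z|\le\tau$.
\item If $A$ is a single-qubit Pauli matrix and $A(z)=e^{iKz}Ae^{-iKz}$, then $\|[G,A(z)]\|\le8k\lambda\,e^{2k\lambda|\re z|}$ whenever $|\im z|\le\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For a string $W$ we have $|[G,W]|_1\le2\lambda|W|$, and each string in $[G,W]$ has weight at most $|W|+k$. So the $j$th commutator multiplies the norm by at most $2\lambda kj$.

(b) The imaginary part of $z$ contributes a unitary conjugation. For real $z$, part (a) bounds the $m$th term of the exponential series by $2^{-m}$.

(c) For real $t$, let $J(t)$ be the maximum of $\|[G,A'(t)]\|$ over all single-qubit Pauli matrices $A'$. For a string $W$, the operator $W(t)$ is a product of $|W|$ unitaries of the form $A'(t)$. The Leibniz rule gives $\|[G,W(t)]\|\le|W|J(t)$. Now
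\[
A'(t)=A'+i\int_0^t[K,A'](s)\,ds,
\]
and $[K,A']$ is a combination of strings of weight at most $k$ with $|[K,A']|_1\le2\lambda$. Therefore $J(t)\le2\lambda+2k\lambda\,|\int_0^tJ|$, and Gr\"onwall's inequality gives $J(t)\le2\lambda e^{2k\lambda|t|}$. For $z=t+is$, expand in powers of $s$ and apply (a). This bounds $\|[G,A(z)]\|$ by $\sum_m2^{-m}k(m+1)J(t)=4kJ(t)$.
\end{proof}

\section{Deferred calculations from Section~\ref{sec:stat}}\label{app:calc}

\subsection{Properties of the filtered operators}

\begin{lemma}\label{lem:F}
Let $c_\sigma=(4\pi\sigma^2)^{1/4}$. For every $K\in\cK$:
\begin{enumerate}[label=(\alph*)]
\item $F_u^\dagger=F_{-u}$ and $\int F_u^\dagger F_u\,du=I$;
\item $[K,F_u]=uF_u+\sigma^2\partial_uF_u$;
\item $\int F_u\,du=c_\sigma A$ and $\int uF_u\,du=c_\sigma[K,A]$;
\item $\|F_u\|\le4\sigma^{-1/2}e^{-\tau|u|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{eq:F} and Plancherel's theorem, since $A(t)$ is Hermitian, $A(t)^2=I$ and $\int f^2=1$.

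Write $A$ as a finite sum $\sum_\nu A_\nu$ with $[K,A_\nu]=\nu A_\nu$. Then
\[
F_u=(\pi\sigma^2)^{-1/4}\sum_\nu e^{-(\nu-u)^2/2\sigma^2}A_\nu .
\]
Differentiating this formula gives (b), and integrating it gives (c).

For (d), move the contour in \eqref{eq:F} to $\im t=-\tau\operatorname{sign}(u)$. There $|e^{-iut}|=e^{-\tau|u|}$, the modulus of $f$ grows by a factor of at most $e^{\sigma^2\tau^2/2}\le2$, and $\|A(t)\|\le2$ by Lemma~\ref{lem:comm}(b). Finally, $(2\pi)^{-1/2}\int f\le\sigma^{-1/2}$.
\end{proof}

Substituting \eqref{eq:F} into the definition of the score gives
\begin{equation}\label{eq:time}
\Gamma_K(G)=\re\iint\widehat w(s-t)f(s)f(t)\tr\big(\rho\,A(s)[G,A(t)]\big)\,ds\,dt,
\end{equation}
where $\widehat w(x)=\frac1{2\pi}\int w(u)e^{iux}du$ satisfies $|\widehat w|\le1/4$.

\subsection{An oracle from Pauli measurements}

We first approximate the score by a polynomial in $K$ whose degree does not depend on $n$. The method is analytic continuation, as in \cite{wa}.

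\begin{lemma}\label{lem:poly}
There are an integer $m$ and complex numbers $c_{ab}$, computable from $k,\lambda,\sigma$ alone, such that for all $K,G\in\cK$,
\[
\Big|\Gamma_K(G)-\re\sum_{a,b=0}^mc_{ab}\tr\big(\rho\,\ad_K^a(A)\,[G,\ad_K^b(A)]\big)\Big|\le\frac{\sigma^2}{16}.
\]
\end{lemma}

\begin{proof}
Let $\Phi_1(z)=f(z)A(z)$ and $\Phi_2(z)=f(z)[G,A(z)]$. By Lemma~\ref{lem:comm}(b) and (c), on the strip $|\im z|\le\tau$ these entire functions satisfy
\[
\|\Phi_j(z)\|\le16k\lambda\,f(\re z)\,e^{2k\lambda|\re z|}.
\]
The right side is bounded by some $\Lambda=\Lambda(k,\lambda,\sigma)$ and is integrable in $\re z$. So we can choose $T=T(k,\lambda,\sigma)$ such that restricting \eqref{eq:time} to $[-T,T]^2$ changes it by at most $\sigma^2/32$.

The map $z(\zeta)=(4\tau/\pi)\operatorname{artanh}\zeta$ sends the unit disk onto the open strip, and it fixes $0$. By Cauchy's estimate, the Taylor coefficients of $\Phi_j(z(\zeta))$ have norm at most $\Lambda$. The interval $[-T,T]$ corresponds to real $\zeta$ with $|\zeta|\le q:=\tanh(\pi T/4\tau)<1$. Truncating the Taylor series at degree $m$ therefore approximates $\Phi_j$ on $[-T,T]$ within $\Lambda q^{m+1}/(1-q)$. Choose $m$ so that substituting both truncations changes the restricted integral by at most $\sigma^2/32$.

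By the chain and product rules, the Taylor coefficients of degree at most $m$ are linear combinations of $\ad_K^a(A)$ for $\Phi_1$, and of $[G,\ad_K^a(A)]$ for $\Phi_2$, with $a\le m$. The scalars in these combinations depend only on $\sigma$ and $\tau$. Integrating over $s$ and $t$ gives the $c_{ab}$.
\end{proof}

We call $\muh$ \emph{$(r,\eta)$-accurate} if $\muh(I)=1$ and, for every string $W$ of weight at most $r$, we have $|\muh(W)|\le1$ and $|\muh(W)-\tr(\rho W)|\le\eta$. We extend $\muh$ linearly to combinations of such strings.

\begin{lemma}\label{lem:oracle1}
There are $r\ge k$, $\eta>0$ and $S$, depending only on $k,\lambda,\sigma$, such that every $(r,\eta)$-accurate $\muh$ yields a classical score oracle with range $2MS$. A call uses $O_{k,\lambda,\sigma}(n^{k-1})$ operations and $O_{k,\lambda,\sigma}(1)$ values of $\muh$.
\end{lemma}

\begin{proof}
Set
\[
r=k(2m+3),\qquad S=1+\sum_{a,b}|c_{ab}|\,a!\,(b+1)!\,(2k\lambda)^{a+b+1},\qquad\eta=\frac{\sigma^2}{16S}.
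\]
By Lemma~\ref{lem:comm}(a), the operator $\sum_{a,b}c_{ab}\ad_K^a(A)[G,\ad_K^b(A)]$ has $|\cdot|_1$ norm at most $S$, and it involves only strings of weight at most $r$. Replacing $\tr(\rho\,\cdot)$ by $\muh$ in Lemma~\ref{lem:poly} thus adds an error of at most $\sigma^2/16$. This holds simultaneously for all $K,G\in\cK$.

We do not expand the commutators, which would take time $n^{\Theta(km)}$. We sample one term of each instead. Given a multiple $\gamma W$ of a string, let $\Lambda_W\le\lambda|W|$ be the sum of $|K_P|$ over the strings $P$ that anticommute with $W$. Draw such a $P$ with probability $|K_P|/\Lambda_W$, and move to $2\Lambda_W\operatorname{sign}(K_P)\,\gamma PW$. If $\Lambda_W=0$, move to $0$. The result has expectation $[K,\gamma W]$, and the step inspects $O(|W|n^{k-1})$ coefficients. After $a$ steps from $A$ we obtain a multiple $Y_a$ of a single string with
\[
\E Y_a=\ad_K^a(A),\qquad|Y_a|_1\le a!\,(2k\lambda)^a .
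\]
Draw two independent sequences $(Y_a)$ and $(Y'_b)$ in this way, and an independent uniform $P\in\cP$. Return the vector whose only nonzero entry is
\[
g_P=M\re\sum_{a,b}c_{ab}\,\muh\big(Y_a[P,Y'_b]\big).
\]
Then $|g_P|\le2MS$. Moreover $\ip{\E g}{G}=\re\sum_{a,b}c_{ab}\,\muh(\ad_K^a(A)[G,\ad_K^b(A)])$, which is within $\sigma^2/8$ of $\Gamma_K(G)$.
\end{proof}

\subsection{An oracle from quantum circuits}

\begin{lemma}\label{lem:oracle2}
There is a score oracle with range $2M/\sigma$ that uses two copies of $\rho$ and $(M\lambda/\sigma)^{O(1)}$ gates per call.
\end{lemma}

\begin{proof}
Draw $s,t\sim N(0,\sigma^{-2})$, a point $u$ with density $2w/\pi$, and a uniform $P\in\cP$, all independently. Since $(\int f)^2=2\sqrt\pi/\sigma$, formula \eqref{eq:time} reads
\[
\Gamma_K(P)=\frac{\sqrt\pi}{2\sigma}\,\E_{s,t,u}\big[\re\tr(\rho V_1)-\re\tr(\rho V_2)\big],
\]
where $V_1=e^{iu(s-t)}A(s)PA(t)$ and $V_2=e^{iu(s-t)}A(s)A(t)P$ are unitary. A Hadamard test on one copy of $\rho$ returns a sign $\xi_j$ with mean $\re\tr(\rho V_j)$. Return the vector whose only nonzero entry is
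\[
g_P=M\frac{\sqrt\pi}{2\sigma}(\xi_1-\xi_2).
\]
With exact unitaries, $\ip{\E g}{G}=\Gamma_K(G)$.

Every $G\in\cK$ has $|G|_1\le n\lambda$, so we can afford a bias of $\sigma^2/(8n\lambda)$ in each coordinate of $\E g$. Return $0$ if $|s|$ or $|t|$ exceeds a large enough fixed power of $M\lambda/\sigma$. By Chebyshev's inequality, this uses at most half of the allowance. Otherwise, implement the evolutions under the known Hamiltonian $K$ by the Trotter formula. Its gate count is polynomial in $M$, $\lambda$, the evolution time and the inverse error \cite{lloyd}. An error of $(M\lambda/\sigma)^{-O(1)}$ suffices for the other half.
\end{proof}

\section{Proofs of the main theorems}\label{app:proofs}

Give the space of operators the inner product $\ip{Y}{Y'}_\rho=\tr(\rho Y^\dagger Y')$. The associated norm satisfies $\|Y\|_\rho\le\|Y\|$. Let $\Omega=\ad_H$. Choose an eigenbasis of $H$, with energies $E_a$ and Gibbs probabilities $\rho_a$. The matrix units $|a\rangle\langle b|$ are orthogonal eigenvectors of $\Omega$, so $\Omega$ is self-adjoint. For any function $h$,
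\[
\ip{Y}{h(\Omega)Y}_\rho=\sum_{a,b}\rho_b\,|Y_{ab}|^2\,h(E_a-E_b).
\]
Exchanging $a$ and $b$ and using $\rho_a=\rho_be^{-(E_a-E_b)}$ gives the equilibrium identity
\begin{equation}\label{eq:kms}
\ip{Y^\dagger}{h(\Omega)Y^\dagger}_\rho=\ip{Y}{e^{-\Omega}h(-\Omega)Y}_\rho .
\end{equation}

\subsection{Analysis of $Q$}

\begin{lemma}\label{lem:Q}
For every $K\in\cK$ we have $Q_A(K)\ge-\sigma^2/2$ and
\[
\big\|e^{-|\Omega|}[H-K,A]\big\|_\rho\le C_0\,\sigma^{-1/2}\log^2(1/\sigma)\,\sqrt{Q_A(K)+\sigma^2}.
\]
\end{lemma}

\begin{proof}
Let $a(u)=\|F_u\|_\rho^2$. By Lemma~\ref{lem:F}(a), $\int a=1$. Define
\[
\cE=\int w(u)\,\ip{F_u}{(\Omega-u)F_u}_\rho\,du .
\]

\emph{Step 1: $Q$ is close to $\cE$.} By definition, $\Gamma_K(H)=\cE+\int u\,w(u)a(u)\,du$. By Lemma~\ref{lem:F}(b),
\[
\Gamma_K(K)=\int u\,w(u)a(u)\,du+\frac{\sigma^2}2\int w(u)a'(u)\,du .
\]
The first integral cancels in $Q_A(K)$. Integrating the second by parts and using $|w'|\le1$, we get
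\begin{equation}\label{eq:QE}
|Q_A(K)-\cE|\le\sigma^2/2 .
\end{equation}

\emph{Step 2: $\cE$ is a positive form.} In the definition of $\cE$, replace $u$ by $-u$. Using $F_{-u}=F_u^\dagger$, the relation $w(-u)=e^uw(u)$ and \eqref{eq:kms}, we find
\[
\cE=-\int w(u)\,\ip{F_u}{(\Omega-u)e^{-(\Omega-u)}F_u}_\rho\,du .
\]
Adding the two expressions for $\cE$ gives
\begin{equation}\label{eq:sym}
2\cE=\int w(u)\,\ip{F_u}{(\Omega-u)\big(1-e^{-(\Omega-u)}\big)F_u}_\rho\,du .
\end{equation}
For real $\omega$ and $x=\omega-u$, we have $x(1-e^{-x})=|x|\,(1-e^{-|x|})\max(1,e^{-x})$. The last two factors satisfy
\[
1-e^{-|x|}\ge\frac{|x|}{1+|x|}\ge\frac{|x|\,e^{-|\omega|}}{1+|u|},\qquad\max(1,e^{-x})\ge\frac{1+e^u}2\,e^{-|\omega|}.
\]
Hence $w(u)\,x(1-e^{-x})\ge x^2e^{-2|\omega|}/(2(1+|u|)^3)$. Applying this to the spectrum of $\Omega$ in \eqref{eq:sym} yields
\begin{equation}\label{eq:pos}
\int\frac{\|e^{-|\Omega|}(\Omega-u)F_u\|_\rho^2}{(1+|u|)^3}\,du\le4\cE .
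\end{equation}
In particular $\cE\ge0$, and the first claim follows from \eqref{eq:QE}.

\emph{Step 3: $\cE$ controls the prediction error.} By Lemma~\ref{lem:F}(c),
\[
c_\sigma[H-K,A]=\int(\Omega-u)F_u\,du .
\]
Apply $e^{-|\Omega|}$ to both sides, and split the integral at $|u|=R:=(3/\tau)\log(1/\sigma)$. By Cauchy--Schwarz and \eqref{eq:pos}, the part with $|u|\le R$ has $\rho$-norm at most $(8R(1+R)^3\cE)^{1/2}$. Since $e^{-|\omega|}|\omega-u|\le1+|u|$, Lemma~\ref{lem:F}(d) bounds the other part by
\[
4\sigma^{-1/2}\int_{|u|>R}(1+|u|)e^{-\tau|u|}\,du\le C_0\,\sigma^{-1/2}e^{-\tau R/2}=C_0\,\sigma .
\]
By \eqref{eq:QE}, both $\cE$ and $\sigma^2/2$ are at most $Q_A(K)+\sigma^2$. Dividing by $c_\sigma\ge\sqrt\sigma$ completes the proof.
\end{proof}

\subsection{From prediction error to coefficients}

\begin{lemma}\label{lem:coef}
Let $K\in\cK$, and suppose that $\|e^{-|\Omega|}[H-K,A]\|_\rho\le\theta\le1$. Then every $P\in\cP$ that anticommutes with $A$ satisfies $|m_P(H)-m_P(K)|\le C_0\,\theta^{\tau^2}$.
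\end{lemma}

\begin{proof}
Let $O=[H-K,A]$. It is a combination of strings of weight at most $k$, and $|O|_1\le4\lambda$. By Lemma~\ref{lem:comm}(b),
\[
\|e^{\tau|\Omega|}O\|_\rho\le\|e^{\tau\Omega}O\|+\|e^{-\tau\Omega}O\|\le16\lambda .
\]
H\"older's inequality for the spectral measure of $O$ then gives
\[
\|O\|_\rho\le\|e^{-|\Omega|}O\|_\rho^{\tau/(1+\tau)}\,\|e^{\tau|\Omega|}O\|_\rho^{1/(1+\tau)}\le C_0\,\theta^{\tau/(1+\tau)}.
\]

Next let $V$ be any unitary, and let $U$ be a string of weight at most $k$. The function
\[
\varphi(z)=\tr(\rho\,VO\rho^zU\rho^{-z})
\]
is entire and is bounded on vertical strips. On the line $\re z=-\tau$, Lemma~\ref{lem:comm}(b) gives $|\varphi|\le8\lambda$. On the line $\re z=1/2$ we have $\varphi(z)=\tr(\rho^{1/2}VO\rho^{1/2}U')$ for a unitary $U'$. There, Cauchy--Schwarz for the Hilbert--Schmidt norm gives $|\varphi|\le\|O\|_\rho$. By the three-lines theorem,
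\begin{equation}\label{eq:three}
|\tr(\rho\,VOU)|=|\varphi(0)|\le C_0\|O\|_\rho^{2\tau/(1+2\tau)}\le C_0\,\theta^{\tau^2}.
\end{equation}
The last step uses $(1+\tau)(1+2\tau)\le2$, which holds because $\tau\le1/4$.

Finally, write $H-K=\sum_{P'}P'\otimes D_{P'}$. Here $P'$ runs over all $4^{|P|}$ strings on $\supp P$, and $D_{P'}$ acts on the other qubits. Then $m_P(H)-m_P(K)=\tr(\rho D_P)$. The matrix $A$ acts inside $\supp P$, so
\[
APO=2\sum_{P':\,P'A=-AP'}APP'A\otimes D_{P'}.
\]
Conjugate by a uniformly random string $U$ on $\supp P$. On average this removes every term except $P'=P$, so $\E_U[UAPOU]=2D_P$. Applying \eqref{eq:three} with $V=UAP$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:est}}\label{app:main}

We first analyze Algorithm~\ref{alg:est} with an arbitrary oracle.

\begin{lemma}\label{lem:main}
Let $\sigma=(\eps/C_1)^{3/\tau^2}$ for a large enough constant $C_1=C_1(k,\lambda)$. Run Algorithm~\ref{alg:est} with a score oracle of range $B$, a $(k,\eps/(2\lambda))$-accurate $\muh$, and
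\[
L=\big\lceil2^{11}\lambda^2B^2\sigma^{-4}\big(n+\log(4n/\delta)\big)\big\rceil .
\]
Then, with probability at least $1-\delta/2$, we have $|\widehat m_P-m_P(H)|\le\eps$ for all $P\in\cP$.
\end{lemma}

\begin{proof}
Fix $A$, and let $\bar g_\ell$ be the expectation of $g_\ell$ given $K_\ell$ and the earlier rounds. Definition~\ref{def:oracle}, applied to $G=H$ and to $G=K_\ell$, gives
\[
Q_A(K_\ell)\le\frac{\sigma^2}4+\ip{g_\ell}{H-K_\ell}+\ip{\bar g_\ell-g_\ell}{H-K_\ell}.
\]
By Condition~\ref{cond}, the middle terms have average at most $\lambda B\sqrt{n/L}\le\sigma^2/8$. The last terms are martingale differences bounded by $4\lambda B$. By Azuma's inequality, their average exceeds $\sigma^2/8$ with probability at most $\delta/(4n)$. So, with probability at least $1-\delta/2$, all $2n$ choices of $A$ satisfy
\[
\frac1L\sum_\ell Q_A(K_\ell)\le\frac{\sigma^2}2 .
\]
On this event, Lemma~\ref{lem:Q}, the triangle inequality and the concavity of the square root give
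\[
\big\|e^{-|\Omega|}[H-\overline K^A,A]\big\|_\rho\le C_0\,\sigma^{1/2}\log^2(1/\sigma)\le C_0\,\sigma^{1/3}.
\]
For large $C_1$ this is at most $1$. Since $\cK$ is convex, $\overline K^A\in\cK$ and Lemma~\ref{lem:coef} applies. For $P$ anticommuting with $A$, it gives
\[
|m_P(H)-m_P(\overline K^A)|\le C_0\,\sigma^{\tau^2/3}\le\eps/2 .
\]
Finally $\sum_{W\succeq P}|\overline K^A_W|\le\lambda$, so $|\widehat m_P-m_P(\overline K^A)|\le\eps/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:est}]
Take $\sigma$ from Lemma~\ref{lem:main} and $r,\eta,S$ from Lemma~\ref{lem:oracle1}. Decrease $\eta$ if necessary so that $\eta\le\eps/(2\lambda)$.

We use the estimator of \cite{hkp}. For a string $W$ and one measured copy, record $3^{|W|}$ times the product of the outcomes on $\supp W$ if the chosen bases agree with $W$ there, and $0$ otherwise. This has mean $\tr(\rho W)$. Let $\muh(W)$ be its average over $N$ copies, clipped to $[-1,1]$. There are at most $(4n)^r$ strings of weight at most $r$. By Hoeffding's inequality,
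\[
N=\big\lceil8\cdot9^r\eta^{-2}\log\big(4(4n)^r/\delta\big)\big\rceil=O_{k,\lambda,\eps}(\log(n/\delta))
\]
copies make $\muh$ $(r,\eta/2)$-accurate with probability at least $1-\delta/2$.

Condition on such data. The oracle of Lemma~\ref{lem:oracle1} is then valid for every $K\in\cK$, so the same data can be used in every round. Lemma~\ref{lem:main} gives the error bound.

For the running time, we compute a value of $\muh$ only when it is requested, at a cost of $O(rN)$. We also keep running averages only for the $O(n^{k-1})$ terms that touch the qubit of $A$, since no others enter the output. Up to constants depending on $k,\lambda,\eps$, a round thus costs $n^{k-1}\log(n/\delta)$. There are $2nL$ rounds, and $B=2MS$ gives $L=O(n^{2k+1}\log(n/\delta))$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:supp}}

\begin{proof}
Apply Theorem~\ref{thm:est} with accuracy $\eps_0$. With probability at least $1-\delta$, every $\widehat m_P$ is within $\eps_0$ of $m_P(H)$, and $\muh$ is $(k,\eps_0/\lambda)$-accurate. We show by downward induction on $j=|P|$ that $|\widetilde H_P-H_P|\le e_j$. Given this inequality, the thresholding step ensures that $\widehat H_P=0$ when $H_P=0$, and that $|\widehat H_P-H_P|\le2e_j$ in all cases.

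For $j=k$ the claim holds because $m_P(H)=H_P$. For $j<k$,
\[
|\widetilde H_P-H_P|\le\eps_0+\sum_{W\succ P}|\widehat H_W-H_W|+\sum_{W\succ P}|H_W|\,\big|\muh(WP)-\tr(\rho WP)\big| .
\]
By the induction hypothesis and \ref{c2}, the first sum has at most $d$ nonzero terms, each at most $2e_{j+1}$. By \ref{c1}, the second sum is at most $\eps_0$. The total is at most $2\eps_0+2de_{j+1}\le e_j$. Since $2e_j\le\eps$, the theorem follows. The additional running time is dominated by that of Algorithm~\ref{alg:est}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:acc}}

\begin{proof}
Random Pauli measurements give a $(k,\eps/(2\lambda))$-accurate $\muh$ with probability at least $1-\delta/2$ from $C_0\,\eps^{-2}\log(n/\delta)$ copies, as above. Apply Lemma~\ref{lem:main} with the oracle of Lemma~\ref{lem:oracle2}. Now $B=2M/\sigma$ and $1/\sigma=(C_1/\eps)^{48k^2\lambda^2}$. The algorithm makes
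\[
2nL\le(M\lambda/\sigma)^{O(1)}\log(1/\delta)
\]
oracle calls, and each round costs $(M\lambda/\sigma)^{O(1)}$. This proves the bound for estimation. For support recovery, replace $\eps$ by $\eps_0$ and repeat the proof of Theorem~\ref{thm:supp}.
\end{proof}

\end{document}
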